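\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.25in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\spn}{span}
\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\HB}{\overline H}

\title{Symmetric chains in Bruhat intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Stanley asked whether Bruhat orders can be partitioned into symmetric chains. For the classical Weyl groups this follows from Lehmer codes, but such codes do not exist in all types. We prove, without using the classification, that the Bruhat order of every finite Coxeter group has the normalized matching property and a symmetric chain decomposition. More generally, a lower Bruhat interval of a finite Coxeter group has a symmetric chain decomposition if and only if it is rank-symmetric. The proof replaces a Lehmer code by commuting matrices of linear forms acting on a cohomology ring.
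\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let $(W,S)$ be a finite Coxeter system with length function $\ell$ and longest element $w_0$. We write $\le$ for the Bruhat order and $[e,w]=\{v\in W:v\le w\}$. This interval is a graded poset with rank function $\ell$, and $[e,w_0]=W$.

A graded poset $P=P_0\sqcup\dots\sqcup P_n$ is \emph{rank-symmetric} if $|P_k|=|P_{n-k}|$ for all $k$. A \emph{symmetric chain} is a saturated chain running from some rank $k$ to the rank $n-k$, and a \emph{symmetric chain decomposition} is a partition of $P$ into such chains. For $F\subseteq P_k$, let $\nabla F$ be the set of elements covering some member of $F$. The poset has the \emph{normalized matching property}, also called the \emph{LYM property}, if
\begin{equation}\label{eq:nm}
 \frac{|\nabla F|}{|P_{k+1}|}\ \ge\ \frac{|F|}{|P_k|}
 \qquad\text{for all }0\le k<n\text{ and }F\subseteq P_k .
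\end{equation}
Each of the last two properties implies that $P$ is \emph{strongly Sperner}: no union of $j$ antichains is larger than the union of the $j$ largest ranks.

Stanley \cite{Stanley} used the hard Lefschetz theorem to prove that the Bruhat orders of Weyl groups and of their parabolic quotients are strongly Sperner. His argument produces neither \eqref{eq:nm} nor symmetric chains, and he raised the following question.

\begin{problem}[Stanley {\cite[\S7]{Stanley}}]\label{prob}
Do these Bruhat orders have symmetric chain decompositions?
\end{problem}

We solve the problem for the group itself, in every finite type, by one argument. We also determine all lower intervals for which the answer is positive.

\begin{theorem}\label{thm:main}
Let $W$ be a finite Coxeter group and let $w\in W$. Then $[e,w]$ has a symmetric chain decomposition if and only if it is rank-symmetric. In that case it also has the normalized matching property. In particular, the Bruhat order of $W$ has both properties.
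\end{theorem}

\begin{cor}\label{cor:main}
Suppose that $P=[e,w]$ is rank-symmetric, for instance that $w=w_0$.
\begin{enumerate}
\item There is a random maximal chain of $P$ whose element of rank $k$ is uniformly distributed on $P_k$, for every $k$.
\item Every antichain $F\subseteq P$ satisfies $\sum_{v\in F}|P_{\ell(v)}|^{-1}\le1$.
\item For every $u\le w$, the proportion $|[e,u]\cap P_k|/|P_k|$ is a weakly decreasing function of $k$.
\end{enumerate}
\end{cor}

The part of Problem~\ref{prob} concerning proper parabolic quotients is not settled here. Nor do we settle the Sperner property of the weak order in general type, which Gaetz and Gao proved in type $A$ \cite{GGSperner}. Our method establishes \eqref{eq:nm}, and this inequality fails in both of those settings.

\begin{example}\label{ex:fail}
In the right weak order of type $A_3$, the ranks $1$ and $2$ have three and five elements. We have $\nabla\{s_1,s_3\}=\{s_1s_2,s_1s_3,s_3s_2\}$, and $3/5<2/3$.

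The Bruhat order on $S_7/(S_3\times S_4)$ is the lattice of partitions with at most three parts, each at most $4$. Its ranks $3$ and $4$ have three and four elements. The partition $(1,1,1)$ is covered only by $(2,1,1)$, and $1/4<1/3$.
\end{example}

The earlier approach to symmetric chains in Bruhat order is through a \emph{Lehmer code}, that is, an order-preserving and rank-preserving bijection from a product of chains onto $[e,w]$. For $w=w_0$, codes exist in the classical types and in type $H_3$ \cite{Stanley,BS}, but not in types $F_4$ and $H_4$ \cite{BMT,SZ}. Gaetz and Gao \cite{GG} constructed codes for many other rank-symmetric intervals, and we use their result for the proper intervals in types $H_3$ and $H_4$. Apart from these intervals, and an easy check for dihedral groups, our proof does not distinguish types. Our starting point was the work of Gao, Peng and Xu \cite{GPX}, who identify the reachable sets of bounded coclosed sets of roots with translates of lower Bruhat intervals, also by a type-uniform argument.

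The proof has two ingredients. The first, Proposition~\ref{prop:shadow}, is a version of \eqref{eq:nm} for complete intersections. It uses the linearization of forms by matrices, due to Childs \cite{Childs} and to Backelin and Herzog \cite{BH}. Commuting linear forms with noncommutative coefficients are also the tool in the recent proof of the Eisenbud--Green--Harris conjecture \cite{OpenAI}. Proposition~\ref{prop:shadow} can be deduced from that theorem, but we give a short direct proof. This ingredient alone settles the case $w=w_0$.

The second ingredient, Proposition~\ref{prop:ci}, says that the cohomology ring of a rationally smooth Schubert variety is a complete intersection. For smooth Schubert varieties this is a theorem of Akyildiz and Carrell \cite{AC}. The resulting factorization of the Poincar\'e polynomial is known in general by case analysis; see \cite{Slofstra} and its references. Our argument uses the conjugation action on $\overline{BwB}$, whose equivariant cohomology was studied by Webster and Williamson \cite{WW}.

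\section{Preliminaries}\label{sec:prelim}
\subsection{Graded posets}
We need two classical results.
\begin{enumerate}
\item[(P1)] If two graded posets have the normalized matching property and log-concave rank numbers, then so does their product \cite{Harper,HK}. In particular, \eqref{eq:nm} holds in every product of chains.
\item[(P2)] A graded poset with the normalized matching property and with symmetric, unimodal rank numbers has a symmetric chain decomposition \cite{Anderson,Griggs}.
\end{enumerate}
Put $[d]_q=1+q+\dots+q^{d-1}$. A product of such polynomials has symmetric, log-concave, and hence unimodal coefficients.

\subsection{Complete intersections}
Let $R=\CC[x_1,\ldots,x_r]$ with $\deg x_i=1$. By a \emph{complete intersection} we mean a graded algebra $A=R/(f_1,\ldots,f_r)$, where $f_1,\ldots,f_r$ is a homogeneous regular sequence of degrees $d_1,\ldots,d_r\ge1$. Its Hilbert series is $\prod_i[d_i]_q$, and $R$ is a free module of finite rank over $\CC[f_1,\ldots,f_r]$. The basic example is
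\[
 \Lambda=\CC[t_1,\ldots,t_r]/(t_1^{d_1},\ldots,t_r^{d_r}),
\]
whose monomials form a product of chains under divisibility.

By the Auslander--Buchsbaum formula, a finitely generated graded module over a polynomial ring in $r$ variables is free if it has a regular sequence of $r$ homogeneous elements of positive degree. We also use the equality case in Walker's theorem \cite{Walker}: if $A\ne0$ is a graded quotient of $R$ of finite dimension, then
\begin{equation}\label{eq:walker}
 \sum_i\dim\Tor_i^R(A,\CC)=2^r
 \quad\Longrightarrow\quad A\text{ is a complete intersection}.
\end{equation}

\subsection{Schubert classes}\label{sec:schubert}
Let $r=|S|$, and take $R$ to be the ring of polynomial functions on the complexified reflection representation of $W$. By Chevalley's theorem, the coinvariant algebra $A=R/(R^W_+)$ is a complete intersection. It has a basis of Schubert classes $\sigma_v$, with $v\in W$ and $\deg\sigma_v=\ell(v)$. The Chevalley formula, which holds in every finite Coxeter group \cite[Chapter~IV]{Hiller}, shows that
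\begin{equation}\label{eq:chevalley}
 A_1\,\sigma_v\subseteq\spn\{\sigma_{v'}:v'\text{ covers }v\}.
\end{equation}
Thus the classes $\sigma_v$ with $v\not\le w$ span an ideal. Let $A^w$ be the quotient by this ideal. It has the basis $\{\sigma_v:v\le w\}$, and \eqref{eq:chevalley} holds in $A^w$ with covers taken in $[e,w]$.

By the theorem of Carrell and Peterson \cite{Carrell}, together with the positivity of Kazhdan--Lusztig polynomials \cite{EW}, the interval $[e,w]$ is rank-symmetric if and only if $P_{e,w}=1$.

Suppose that $W$ is the Weyl group of a connected semisimple complex group $G$, with Borel subgroup $B=TU$ and opposite unipotent subgroup $U^-$. All cohomology has complex coefficients. After halving degrees, $R$ and $R^W$ are the $T$-equivariant and $G$-equivariant cohomology rings of a point, and $A^w$ is the cohomology ring of the Schubert variety $X_w=\overline{BwB}/B$. The condition $P_{e,w}=1$ says that $X_w$ is rationally smooth. We write $\HB_*$ for Borel--Moore homology and $\HB^T_*$, $\HB^G_*$ for its equivariant versions.

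\section{Proof of the main theorem}\label{sec:proof}
\subsection{Linearizing a regular sequence}
For a finite-dimensional vector space $E$, an element of $R_1\otimes\End(E)$ is a square matrix of linear forms. It acts on $R\otimes E$ and raises degrees by one.

\begin{lemma}[\cite{Childs,BH}]\label{lem:root}
For every nonzero $f\in R_d$ with $d\ge1$, there are a space $E\ne0$ and a matrix $L\in R_1\otimes\End(E)$ such that $L^d=f\cdot\mathrm{id}_E$.
\end{lemma}
\begin{proof}
If $f=\lambda_1\cdots\lambda_d$ is a product of linear forms, take $E=\CC^d$ and $L\eps_j=\lambda_j\eps_{j+1}$, with indices modulo $d$. Every form is a sum of such products, so it remains to pass from two forms $f',f''$ to their sum.

Let $L',L''$ be matrices for $f',f''$, and let $\zeta$ be a primitive $d$th root of unity. Choose $\Sigma,\Omega\in\End(\CC^d)$ with $\Sigma^d=\Omega^d=1$ and $\Omega\Sigma=\zeta\Sigma\Omega$, namely a cyclic shift and a diagonal matrix. Set
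\[
 L=L'\otimes1\otimes\Sigma+1\otimes L''\otimes\Omega.
\]
The two summands commute up to the factor $\zeta$. The Gaussian coefficients $\binom dj_\zeta$ vanish for $0<j<d$, so the $q$-binomial theorem gives $L^d=(f'+f'')\cdot\mathrm{id}$.
\end{proof}

The next lemma is our substitute for a Lehmer code.

\begin{lemma}\label{lem:code}
Let $A$ be a complete intersection with degrees $d_1,\ldots,d_r$. There are a space $E\ne0$ and commuting elements $L_1,\ldots,L_r\in A_1\otimes\End(E)$ such that $t_i\mapsto L_i$ makes $A\otimes E$ a graded $\Lambda$-module isomorphic to $\Lambda\otimes E$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:root} to each $f_i$ to get $E_i$ and $L_i$, and let $L_i$ act on the $i$th factor of $E=E_1\otimes\dots\otimes E_r$. These matrices commute, because they act on different factors and their entries commute. Hence $M=R\otimes E$ is a graded module over $\CC[t_1,\ldots,t_r]$, on which $t_i^{d_i}$ acts as $f_i$.

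Since $M$ is free of finite rank over $\CC[f_1,\ldots,f_r]$, it is finitely generated over $\CC[t_1,\ldots,t_r]$, and $t_1^{d_1},\ldots,t_r^{d_r}$ is a regular sequence on $M$. So $M$ is a graded free $\CC[t_1,\ldots,t_r]$-module. Its Hilbert series is $\dim E/(1-q)^r$, which forces a basis in degree zero. Therefore $M\cong\CC[t_1,\ldots,t_r]\otimes E$. Reducing modulo the elements $t_i^{d_i}$ gives $A\otimes E\cong\Lambda\otimes E$.
\end{proof}

\begin{example}
For the dihedral group of order $2m$, one can choose coordinates in which the basic invariants are $xy$ and $x^m+y^m$. We may then take
\[
 L_1=\begin{pmatrix}0&x\\y&0\end{pmatrix}\otimes1,\qquad
 L_2=1\otimes(x\Sigma+y\Omega)
\]
on $E=\CC^2\otimes\CC^m$. The module $A\otimes E$ becomes a sum of $2m$ copies of the algebra $\CC[t_1,t_2]/(t_1^2,t_2^m)$.
\end{example}

\subsection{Reduction to complete intersections}
\begin{prop}\label{prop:shadow}
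Let $A$ be a complete intersection with $A_{k+1}\ne0$. Every subspace $V\subseteq A_k$ satisfies
\[
 \frac{\dim A_1V}{\dim A_{k+1}}\ \ge\ \frac{\dim V}{\dim A_k}.
\]
\end{prop}
\begin{proof}
Identify $A\otimes E$ with $\Lambda\otimes E$ by Lemma~\ref{lem:code}, and fix a basis $\eps_1,\ldots,\eps_m$ of $E$. Order the basis vectors $t^a\otimes\eps_j$ of $\Lambda\otimes E$ first by $j$ and then lexicographically by $a$. The dimension of a subspace is the number of basis vectors that occur as leading terms of its elements.

Put $N=V\otimes E$. Let $F_j$ be the set of monomials $t^a\in\Lambda_k$ for which $t^a\otimes\eps_j$ is a leading term of an element of $N$. Then $\sum_j|F_j|=m\dim V$. If $y\in N$ has leading term $t^a\otimes\eps_j$ and $t_it^a\ne0$ in $\Lambda$, then $t_iy$ has leading term $t_it^a\otimes\eps_j$. Taking shadows in the product of chains and applying (P1), we obtain
\[
 \dim\sum_it_iN\ \ge\ \sum_j|\nabla F_j|\ \ge\ \frac{\dim\Lambda_{k+1}}{\dim\Lambda_k}\,m\dim V .
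\]
Each $t_i$ acts by a matrix with entries in $A_1$, so $\sum_it_iN\subseteq A_1V\otimes E$. The left side is therefore at most $m\dim A_1V$. Since $A$ and $\Lambda$ have the same Hilbert series, the result follows.
\end{proof}

\begin{cor}\label{cor:reduct}
If $A^w$ is a complete intersection, then $[e,w]$ has the normalized matching property, and its rank generating function has the form $\prod_i[d_i]_q$.
\end{cor}
\begin{proof}
The rank generating function is the Hilbert series of $A^w$. Given a set $F$ of elements of $[e,w]$ of length $k<\ell(w)$, let $V=\spn\{\sigma_v:v\in F\}$. By \eqref{eq:chevalley}, we have $\dim A^w_1V\le|\nabla F|$. Now apply Proposition~\ref{prop:shadow}.
\end{proof}

Since $A^{w_0}=A$, Corollary~\ref{cor:reduct} and (P2) already prove Theorem~\ref{thm:main} for $w=w_0$, in every finite Coxeter group.

\subsection{Attracting sets in a Schubert variety}\label{sec:attract}
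In this subsection and the next, $W$ is a Weyl group and $X=X_w$ is rationally smooth. We fix a representative in $G$ for each $v\in W$, and set
\[
 C_v=X\cap\bigl((v^{-1}Bv)B/B\bigr).
\]

\begin{lemma}\label{lem:attract}
For every $v\in W$, the space $\HB_*(C_v)$ is one-dimensional.
\end{lemma}
\begin{proof}
Choose a regular cocharacter of $T$ whose attracting cells in $G/B$ are the orbits of $v^{-1}Bv$. For each fixed point $p\in X$, let $X_p^+$ and $X_p^-$ be its attracting and repelling sets in $X$. Then $C_v=X^+_{eB}$.

Braden's theorem \cite[Theorem~1]{Braden} says that the natural map $H^k_{X_p^-}(X)\to H_c^k(X_p^+)$ is an isomorphism. It is built from adjunction maps, so it respects mixed Hodge structures. The target has weights at most $k$. Since $X$ is rationally smooth, the source is a Tate twist of the dual of $H_c^{2\ell(w)-k}(X_p^-)$, and has weights at least $k$. Thus $H_c^k(X_p^+)$ is pure of weight $k$; compare \cite[Theorem~8]{Braden}.

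The sets $X_p^+$ are the successive differences in a filtration of $X$ by closed subvarieties. By purity, all connecting maps in the associated long exact sequences vanish. Hence
\[
 \sum_p\dim H_c^*(X_p^+)=\dim H^*(X)=|[e,w]|,
\]
and the right side is the number of fixed points $p$. Each $X_p^+$ carries a $\CC^*$-action with a single fixed point, so it has Euler characteristic $1$, and its summand is nonzero. Every summand therefore equals $1$. Finally, $\HB_*(C_v)$ is dual to $H_c^*(C_v)$.
\end{proof}

\subsection{The conjugation action}
Let $Y=\overline{BwB}\subseteq G$, and let $T$ act on $Y$ by conjugation. We compare $Y$ with the variety
\[
 Z=\{(b,gB)\in B\times G/B:\ g^{-1}bg\in Y\},
\]
on which $t\in T$ acts by $(b,gB)\mapsto(tbt^{-1},tgB)$.

\begin{lemma}\label{lem:Z}
The $R$-module $\HB^T_*(Z)$ is free.
\end{lemma}
\begin{proof}
Let $Z_v\subseteq Z$ be the locus where $gB\in BvB/B$. There we can write $gB=uvB$ for a unique $u$ in $U_v=U\cap vU^-v^{-1}$. The map $(b,uvB)\mapsto(u,(uv)^{-1}b(uv))$ is an isomorphism
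\[
 Z_v\cong U_v\times(Y\cap v^{-1}Bv).
\]
Put $U'=v^{-1}Uv\cap U^-$ and $U''=v^{-1}Uv\cap U$. Multiplication identifies $U'\times T\times U''$ with $v^{-1}Bv$. Since $YB=Y$, a product $u'tu''$ lies in $Y$ exactly when $u'B\in X$, and $u'\mapsto u'B$ maps $U'$ isomorphically onto $(v^{-1}Bv)B/B$. Therefore
\[
 Z_v\cong T\times(U_v\times U''\times C_v).
\]
The torus acts factor by factor, and trivially on the factor $T$. The groups $U_v$ and $U''$ are affine spaces, so the variety in parentheses has one-dimensional Borel--Moore homology by Lemma~\ref{lem:attract}. Its equivariant Borel--Moore homology is then free of rank one. Hence $\HB^T_*(Z_v)$ is free.

Now add the pieces $Z_v$ one at a time, following a linear extension of Bruhat order. Let $Z'$ be the closed union of the pieces preceding $Z_v$, and assume by induction that $\HB^T_*(Z')$ is free. The fixed locus of $Z'\cup Z_v$ is the disjoint union of the closed sets $(Z')^T$ and $T\times\{vB\}$. By the localization theorem, the map
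\[
 \HB^T_*(Z')\longrightarrow\HB^T_*(Z'\cup Z_v)
\]
becomes injective over the fraction field of $R$. Its source is torsion-free, so it is injective. The long exact sequence thus exhibits $\HB^T_*(Z'\cup Z_v)$ as an extension of one free module by another.
\end{proof}

\begin{lemma}\label{lem:Y}
The $R$-module $\HB^T_*(Y)$ is free.
\end{lemma}
\begin{proof}
Let $G$ act on itself by conjugation, and consider the proper $G$-equivariant maps
\[
 \pi\colon\widetilde Y=G\times_BY\longrightarrow G,\qquad
 \mu\colon\widetilde G=G\times_BB\longrightarrow G,
\]
both given by $[g,y]\mapsto gyg^{-1}$. Their fiber product is $G\times_BZ$. Let $K=\pi_*\omega_{\widetilde Y}$ in the $G$-equivariant derived category of $G$, where $\omega$ denotes the dualizing complex. Base change and adjunction give isomorphisms of $R^W$-modules, up to shifts of degree,
\begin{align*}
 \HB^T_*(Y)&\cong\HB^G_*(\widetilde Y)\cong\Hom^\bullet(\CC_G,K),\\
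 \HB^T_*(Z)&\cong\HB^G_*(G\times_BZ)\cong\Hom^\bullet(\CC_{\widetilde G},\mu^!K)
 \cong\Hom^\bullet(\mu_*\CC_{\widetilde G},K).
\end{align*}
The Grothendieck--Springer map $\mu$ is a generically finite map of degree $|W|$ between smooth varieties. Hence the unit and the trace $\CC_G\to\mu_*\CC_{\widetilde G}\to\CC_G$ compose to multiplication by $|W|$, and $\CC_G$ is a direct summand of $\mu_*\CC_{\widetilde G}$.

It follows that $\HB^T_*(Y)$ is a direct summand of $\HB^T_*(Z)$ as an $R^W$-module. The latter is free over $R^W$ by Lemma~\ref{lem:Z}, since $R$ is free over $R^W$. The basic invariants therefore form a regular sequence on the finitely generated $R$-module $\HB^T_*(Y)$, which is consequently free over $R$.
\end{proof}

\begin{prop}\label{prop:ci}
If $W$ is a Weyl group and $[e,w]$ is rank-symmetric, then $A^w$ is a complete intersection.
\end{prop}
\begin{proof}
We compute $\dim H^*(Y)$ in two ways. The map $Y\to X$ is a principal $B$-bundle, so $Y$ is rationally smooth. By Poincar\'e duality and Lemma~\ref{lem:Y}, the equivariant cohomology $H_T^*(Y)$ for the conjugation action is free over $R$. The fixed locus is $T$, so the localization theorem shows that the rank is $\dim H^*(T)=2^r$. By freeness, the Eilenberg--Moore spectral sequence gives $H^*(Y)\cong H_T^*(Y)\otimes_R\CC$. Thus $\dim H^*(Y)=2^r$.

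Next let $B$ act on $Y$ by right multiplication. For this action the equivariant cohomology is $H^*(X)=A^w$, and the $R$-module structure is the one given by the surjection $R\to A^w$. This cohomology is pure, because $X$ is paved by affine spaces. Franz and Weber \cite{FW} proved that the Eilenberg--Moore spectral sequence of an algebraic action of a connected group degenerates whenever the equivariant cohomology is pure. Hence
\[
 \sum_i\dim\Tor_i^R(A^w,\CC)=\dim H^*(Y)=2^r,
\]
and \eqref{eq:walker} applies.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
A poset with a symmetric chain decomposition is rank-symmetric. Conversely, let $[e,w]$ be rank-symmetric. We claim that it has the normalized matching property and that its rank generating function has the form $\prod_i[d_i]_q$. The theorem then follows from (P2).

If $W=W'\times W''$ and $w=(w',w'')$, then $[e,w]=[e,w']\times[e,w'']$ and $P_{e,w}=P_{e,w'}P_{e,w''}$. Both factors are therefore rank-symmetric, by Section~\ref{sec:schubert}. In view of (P1), we may assume that $W$ is irreducible.

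If $w=w_0$, or if $W$ is a Weyl group, then $A^w$ is a complete intersection, by Chevalley's theorem or by Proposition~\ref{prop:ci}. In these cases the claim is Corollary~\ref{cor:reduct}.

If $W$ is dihedral, any two elements of different lengths are comparable, so \eqref{eq:nm} holds. For $w\ne e$ the rank generating function is $[2]_q[\ell(w)]_q$.

In the remaining cases, $W$ has type $H_3$ or $H_4$ and $w\ne w_0$. Gaetz and Gao proved that every such rank-symmetric interval has a Lehmer code \cite[Theorem~1.8 and its proof]{GG}. A Lehmer code preserves ranks and sends covers to covers, so the claim for $[e,w]$ follows from the claim for a product of chains.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By the weighted form of Hall's theorem, \eqref{eq:nm} gives a coupling of the uniform distributions on $P_k$ and $P_{k+1}$ that is supported on cover relations. The Markov chain with these couplings as its steps proves~(1).

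This random chain contains a given element $v$ with probability $|P_{\ell(v)}|^{-1}$, and it meets an antichain at most once. This proves~(2).

For~(3), take $F=P_k\setminus[e,u]$ in \eqref{eq:nm} and note that $\nabla F\subseteq P_{k+1}\setminus[e,u]$.
\end{proof}

\end{document}
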